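\documentclass[12pt]{amsart}
\usepackage[margin=1in]{geometry}
\usepackage{amsmath,amssymb,amsthm,mathrsfs}
\usepackage{hyperref}

\theoremstyle{plain}
\newtheorem{theorem}[subsubsection]{Theorem}
\newtheorem{proposition}[subsubsection]{Proposition}
\newtheorem{lemma}[subsubsection]{Lemma}
\newtheorem{corollary}[subsubsection]{Corollary}
\theoremstyle{definition}
\newtheorem{definition}[subsubsection]{Definition}
\newtheorem{remark}[subsubsection]{Remark}
\newtheorem{notation}[subsubsection]{Notation}

\newcommand{\Q}{\mathbb{Q}}
\newcommand{\C}{\mathbb{C}}
\newcommand{\Qpbar}{\overline{\mathbb{Q}}_p}
\newcommand{\Qpbr}{\breve{\mathbb{Q}}_p}
\newcommand{\mf}{\mathfrak}
\newcommand{\dR}{\mathrm{dR}}
\newcommand{\st}{\mathrm{st}}
\DeclareMathOperator{\End}{End}
\DeclareMathOperator{\Aut}{Aut}
\DeclareMathOperator{\Gal}{Gal}
\DeclareMathOperator{\Lie}{Lie}
\DeclareMathOperator{\GL}{GL}
\DeclareMathOperator{\Spec}{Spec}

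\title[Exceptional fibers are $p$-adically nowhere dense]{Exceptional fibers of algebraic families are $p$-adically nowhere dense}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
Maulik and Poonen proved that, in a family of varieties with good reduction over a $p$-adic field, the Picard number jumps only on a $p$-adically nowhere dense set. Their extension to higher codimension assumes a $p$-adic variational Hodge conjecture. We prove unconditionally, for every smooth projective family and with no hypothesis on its reduction, that Andr\'e's motivic Galois group drops only on a nowhere dense set. Off this set, every algebraic class on every power of the fiber deforms to a motivated class on all fibers. For families over number fields whose monodromy group has no compact factor, we prove a counterpart for Galois representations: if the $p$-adic Galois image at a point is not open in the adjoint monodromy group, then at least half of the conjugates of that point lie in a fixed nowhere dense set.
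\end{abstract}

\maketitle
\setcounter{tocdepth}{1}
\tableofcontents

\section{Introduction}

How often does a member of a family of varieties carry an algebraic cycle that its neighbors lack? Over $\C$, the theorem of Noether and Lefschetz is the model answer: such members fill out a countable union of proper subvarieties of the base. This union can nevertheless be large. It is often dense in the complex topology \cite[\S5.3.4]{Voi03}, and countability does not prevent it from containing every algebraic point. Maulik and Poonen \cite{MP12} discovered that for divisors the $p$-adic topology behaves in the opposite way: the locus where the Picard number jumps is nowhere dense. In this paper we prove such a statement in every codimension and for all powers of the fibers at once (Theorem \ref{thm:main}), together with a version for Galois representations (Theorem \ref{thm:galois}).

\subsection{The problem}
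Throughout we fix a prime $p$ and an isomorphism of fields $\iota:\C_p\simeq\C$.

\begin{notation}\label{not:main}
Let $K\subset\C_p$ be a finite extension of $\Q_p$, let $S$ be a smooth geometrically connected $K$-variety, and let $f:X\to S$ be smooth and projective. We identify $S(\C_p)$ with $S(\C)$ using $\iota$. The words \emph{open}, \emph{closed} and \emph{dense}, applied to subsets of $S(\C_p)$, refer to the $p$-adic topology.

For $s\in S(\C)$, let $M_s$ be the identity component of the Zariski closure of the image of $\pi_1(S(\C),s)$ in $\prod_i\GL(H^i(X_s,\Q))$. Let $G_s\subset\prod_i\GL(H^i(X_s,\Q))$ be the motivic Galois group of $X_s$ in the sense of Andr\'e \cite{And96}. We write $\mf m_s$ and $\mf g_s$ for their Lie algebras.
\end{notation}

The group $G_s$ is defined by \emph{motivated} classes, which are obtained from algebraic classes by allowing the inverse of the hard Lefschetz isomorphism; see \S\ref{ss:motivated}.

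\begin{definition}
A point $s$ is \emph{exceptional} if $M_s\not\subset G_s$.
\end{definition}

By \cite[Th\'eor\`eme 5.2]{And96}, these are the points at which the motivic Galois group is smaller than at a very general point. Equivalently, some power of $X_s$ carries a motivated class which does not come from the geometric generic fiber. Points where the Picard number jumps are exceptional.

The argument of \cite{MP12} uses a theorem of Berthelot and Ogus on lifting line bundles from characteristic $p$. Its analogue in higher codimension is Emerton's $p$-adic variational Hodge conjecture, which is open, and the results of \cite[\S9]{MP12} on cycles of higher codimension are conditional on it. The problem is to obtain nowhere density without such a lifting theorem.

\subsection{Main results on algebraic cycles}

\begin{theorem}\label{thm:main}
With notation as in \ref{not:main}, the set of exceptional points is contained in a closed nowhere dense subset $Z\subset S(\C_p)$.
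\end{theorem}

No integral model of $f$ appears in the statement, so fibers with bad reduction are allowed. For algebraic cycles we obtain the following.

\begin{corollary}\label{cor:cycles}
Let $s\in S(\C_p)\setminus Z$, and let $\delta$ be the class of an algebraic cycle on a power $X_s^n$. Then $\delta$ extends to a flat section over a connected finite \'etale cover of $S_\C$, and this section is a motivated class, in particular a Hodge class, at every point.

If Grothendieck's variational Hodge conjecture holds, then for all $j$ and $n$ the rank of the group of codimension $j$ cycles on $X_s^n$ modulo homological equivalence equals its generic value for every $s\notin Z$.
\end{corollary}

Thus the conditional result of \cite{MP12} needs only the classical variational Hodge conjecture, which follows from the Hodge conjecture or from the standard conjectures.

We can also control the Hodge locus of positive period dimension. For an irreducible closed subvariety $W\subset S_\C$, let $M_W$ be the connected algebraic monodromy group of $f$ over the smooth locus of $W$.

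\begin{corollary}\label{cor:hodge}
Suppose $\mf m_s$ is a simple Lie algebra over $\Q$. Then $Z$ contains every irreducible closed $W\subset S_\C$ with $1\neq M_W\neq M_S$. In particular, if the generic Mumford--Tate group has $\Q$-simple adjoint group, then the Hodge locus of positive period dimension is nowhere dense in $S(\C_p)$.
\end{corollary}

In the complex topology this locus is frequently dense \cite{BKU24,KU23}.

\subsection{Main results on Galois representations}\label{ss:intro-galois}
Now let $k$ be a number field, $S$ a smooth geometrically connected $k$-variety, and $f:X\to S$ smooth and projective. Each embedding $\tau:k\to\C_p$ gives a family over $S_\tau$ as in \ref{not:main}, and we put $S(\C_p)=\coprod_\tau S_\tau(\C_p)$. A closed point $s$ with residue field $k'$ has one \emph{conjugate} $\sigma(s)\in S(\C_p)$ for each embedding $\sigma:k'\to\C_p$.

The Lie algebra of the geometric monodromy group of $\bigoplus_iR^if_*\Q_p$ is a lisse sheaf $\mf m_p$ of semisimple Lie algebras on $S$. For $s$ as above, let
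\[
\mf h_s\subset\Lie\Aut(\mf m_{p,s})=\mf m_{p,s}
\]
be the Lie algebra of the image of $\Gal(\overline{k'}/k')$ in $\Aut(\mf m_{p,s})$. The image is open exactly when $\mf h_s=\mf m_{p,s}$. We say that $f$ has \emph{no compact factors} if, for every $\tau$, the real points of the connected monodromy group of $f_\tau$ have no compact simple factor. This holds, for example, when the monodromy Lie algebra is absolutely simple.

\begin{theorem}\label{thm:galois}
There is a closed nowhere dense subset $Z'\subset S(\C_p)$ such that the following hold for every closed point $s$ of $S$.
\begin{enumerate}
\item Suppose $f$ has no compact factors and $\mf h_s\neq\mf m_{p,s}$. Then at least half of the conjugates of $s$ lie in $Z'$. All of them do if $\mf h_s$ is reductive, or if the residue field of $s$ contains no CM field.
\item For arbitrary $f$, if no conjugate of $s$ lies in $Z'$, then $\mf h_s$ contains every simple ideal of $\mf m_{p,s}$ that has a non-zero Hodge--Tate weight at some place above $p$.
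\end{enumerate}
\end{theorem}

Hilbert's irreducibility theorem produces many points with open image over any one number field \cite[\S10.6]{Ser89}. The point of Theorem \ref{thm:galois} is that a single set $Z'$ works for all number fields. Here is a concrete case.

\begin{corollary}\label{cor:hypersurfaces}
Let $n$ be odd, let $d\geq3$, and let $S/\Q$ be the space of smooth hypersurfaces of degree $d$ in $\mathbb P^{n+1}$. There is a dense open $U\subset S(\C_p)$ with the following property. If $Y$ is such a hypersurface over a number field and more than half of its conjugates lie in $U$, then the Galois representation $H^n(Y_{\overline\Q},\Q_p)$ has open image in the group of symplectic similitudes, and the Tate conjecture with $\Q_p$-coefficients holds for all powers of $Y$.
\end{corollary}

\begin{remark}
Three questions remain open. We do not prove the variational Hodge conjecture, so the second part of Corollary \ref{cor:cycles} is conditional. We say nothing about components of the Hodge locus of period dimension zero, where Hodge classes are not known to be motivated. Finally, Theorem \ref{thm:galois} concerns $\ell$-adic cohomology only for $\ell=p$.
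\end{remark}

\subsection{Proofs}
We never lift a cycle. Instead we ask only whether the flat section through its class stays in the Hodge filtration. This is a question about formal power series, so it can be studied both $p$-adically and complex-analytically.

In the crystalline step (Proposition \ref{prop:crystalline}) we show that, off a nowhere dense set, the flat section through any inertia-invariant class stays in $F^0$. On a small disc, all such classes at all points lie in one finite-dimensional $\Q_p$-vector space of Frobenius invariants. Such a space is locally compact, while $\C_p$ is not. In the analytic step (Proposition \ref{prop:analytic}) we deduce that the whole monodromy orbit of the class lies in $F^0$. For a rational class this forces the orbit to be finite.

These steps treat one tensor construction at a time, and a countable union of nowhere dense sets may be dense. To treat all powers of the fiber, we apply them to a single class, the projector onto $\mf g_s$. For Theorem \ref{thm:galois} we apply them to the line $\det\mf h_s$. Here no rational structure is available. We use in its place the purity of the character $\det\mf h_s$, which relates its Hodge--Tate weights at different conjugates of $s$.

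\subsection{Related work}
The closest antecedent is \cite{MP12}. We take from it the strategy of trapping the jumping locus in the zeros of a finite-dimensional $\Q_p$-vector space of analytic functions, and Lemma \ref{lem:zeros} is essentially due to Maulik and Poonen. Christensen \cite{Chr18} and Ambrosi \cite{Amb23} studied the specialization of N\'eron--Severi groups in positive characteristic, and Fu \cite{Fu25} has proposed a nowhere density conjecture for Hecke orbits. The existence of non-exceptional algebraic points is due to Andr\'e \cite{And96}. Cadoret and Tamagawa \cite{CT12} prove finiteness theorems over curves for a fixed number field, and Terenzi \cite{Ter26} studies the exceptional locus for Nori motives. These results do not address the topology of the locus in $S(\C_p)$.

The passage from a formal flat section in the Hodge filtration to a finite monodromy orbit appears in the form we need in Lam--Litt \cite[Proposition 3.3.2]{LL25}; it goes back to Katz \cite{Kat72}. Shimizu's theorem \cite{Shi22} was used by Betts and Stix \cite{BS25} to construct $p$-adic period maps at places of bad reduction, and we use it in the same way. The use of purity to constrain the Hodge--Tate weights of a subrepresentation comes from Faltings \cite{Fal83} and Lawrence--Venkatesh \cite{LV20}. Cadoret and Stix \cite{CS} have applied $p$-adic period maps to the points with toric Galois image.

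\section{Preliminaries on monodromy and motivated classes}

We use Notation \ref{not:main} until \S\ref{s:galois}.

\subsection{Tensor constructions}\label{ss:tensor}
A \emph{tensor construction} $T$ is an object built from the relative cohomology groups of $f$ and Tate twists by direct sums, tensor products, duals and exterior powers. It has a Betti realization $T_B$, a $p$-adic realization $T_p$, and a de Rham realization $(T_\dR,\nabla,F^\bullet)$. If $T$ is pure, then $T_B$ is a polarizable variation of Hodge structure with a monodromy-invariant lattice.

Let $E$ be the tensor construction of weight zero with
\[
E_{B,s}=\bigoplus_i\End H^i(X_s,\Q).
\]
It carries the trace form, which is non-degenerate on the Lie algebra of any reductive subgroup of $\prod_i\GL(H^i(X_s,\Q))$.

By theorems of Deligne, $M_s$ is semisimple and the $\mf m_s$ form a sub-variation of Hodge structure of $E_B$; see \cite[\S4.2]{Del71} and \cite[\S5]{And92}. The operator which is multiplication by $j$ on $\mf m_s^{j,-j}$ is a derivation of $\mf m_{s,\C}$. It therefore equals $\operatorname{ad}(h_s)$ for a unique $h_s\in\mf m_{s,\C}$. In particular every ideal of $\mf m_{s,\C}$ is the sum of its Hodge components.

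Let $\mf m_s^+$ be the ideal of $\mf m_{s,\C}$ generated by $h_s$. It is the sum of the simple ideals which are not purely of type $(0,0)$. The polarization is invariant and definite on a real ideal of type $(0,0)$. Hence $\mf m_s^+=\mf m_{s,\C}$ if $M_s(\mathbb R)$ has no compact simple factor.

\subsection{Motivated classes}\label{ss:motivated}
A motivated class on a smooth projective complex variety $Y$ is a class of the form $\mathrm{pr}_{Y*}(\alpha\cup\star\beta)$. Here $\alpha,\beta$ are algebraic classes on $Y\times Y'$ for some smooth projective $Y'$, and $\star$ is the Lefschetz involution of a product polarization. By the K\"unneth formula and Poincar\'e duality, one can speak of motivated classes in $T_{B,s}$. We use the following facts from \cite{And96}.
\begin{enumerate}
\item[(M1)] The group $G_s$ is reductive and contains the Mumford--Tate group of $X_s$. The $G_s$-invariants in $\End(E_{B,s})$ are motivated. The image of an algebraic correspondence in $H^*(X_s^n,\Q)$ is $G_s$-stable, and so is the line spanned by a motivated class.
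\item[(M2)] If $Y$ is defined over an algebraically closed subfield of $\C$, then every motivated class on $Y$ can be written using data defined over that subfield.
\item[(M3)] A flat section of the cohomology of a smooth projective family over a smooth connected base is motivated at every point if it is motivated at one point \cite[Th\'eor\`eme 0.5]{And96}.
\end{enumerate}

The next lemma is a form of Andr\'e's theorem of the fixed part \cite[\S5.1]{And96}.

\begin{lemma}\label{lem:normal}
Let $W\subset S_\C$ be an irreducible closed subvariety, and $s$ a smooth point of $W$. Then $G_s$ normalizes $M_W$. In particular, the orthogonal projector of $E_{B,s}$ onto $\mf m_s$ is motivated.
\end{lemma}

\begin{proof}
Choose a finite \'etale cover $W'$ of the smooth locus of $W$ over which the algebraic monodromy group is $M_W$. By the global invariant cycle theorem \cite[4.1.1]{Del71}, the space $H^*(X_s^n,\Q)^{M_W}$ is the image of the cohomology of a smooth compactification of the $n$-th fiber power of $X_{W'}/W'$. It is thus $G_s$-stable by (M1). The group $M_W$ is reductive and fixes the class of the diagonal, which identifies $H^*(X_s,\Q)$ with its dual. So $M_W$ is the pointwise stabilizer of these spaces, and $G_s$ normalizes it.

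Taking $W=S_\C$, we see that the projector onto $\mf m_s$ commutes with $G_s$. It is motivated by (M1).
\end{proof}

\section{Preliminaries on \texorpdfstring{$p$}{p}-adic Hodge theory}

\subsection{The comparison isomorphism}\label{ss:comparison}
By \cite{Sch13}, each $T_p$ is a de Rham local system with associated filtered flat bundle $T_\dR$. At a point $s\in S(L)$, with $L\subset\C_p$ finite over $K$, this gives a Galois-equivariant filtered isomorphism
\[
T_{p,s}\otimes_{\Q_p}B_\dR\simeq T_{\dR,s}\otimes_LB_\dR.
\]
It is compatible with pullback, cup product, Poincar\'e duality and cycle classes; see \cite[\S3]{BS25}. It is therefore compatible with $\star$ and with motivated classes.

Let $\breve L\subset\C_p$ be the completion of the maximal unramified extension of $L$. If $v\in T_{p,s}$ is fixed by the inertia group of $L$, then $v\otimes1$ corresponds to an element of $F^0T_{\dR,s}\otimes_L\breve L$. Allowing $L$ to grow, we attach to every $v$ fixed by an open subgroup of inertia a class
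\[
v_\dR\in F^0T_{\dR,s}\otimes\C_p.
\]
By (M2), the $p$-adic realization $v$ of a motivated class at $s$ is fixed by an open subgroup of the Galois group, and $v_\dR$ is its de Rham realization.

\subsection{Local constancy of the Frobenius module}
Fix a branch of the $p$-adic logarithm, and hence an embedding $B_\st\subset B_\dR$. Shimizu proved that a de Rham local system becomes horizontal semistable near any classical point, after a finite extension of the ground field. We use this theorem together with its specialization to the points of such a neighborhood.

\begin{theorem}[{Shimizu \cite{Shi22}; see also \cite[\S3]{BS25}}]\label{thm:shimizu}
Let $T$ be a tensor construction and $s_0\in S(\Qpbar)$. There exist a finite extension $L/K$, a closed polydisc $B\subset S_L^{\mathrm{an}}$ which is a neighborhood of $s_0$, an isocrystal $(D,\varphi)$ over the maximal unramified subfield $L_0$ of $L$, and an isomorphism of flat bundles
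\[
(D\otimes_{L_0}\mathscr O_B,1\otimes d)\simeq(T_\dR,\nabla)|_B
\]
with the following property. For every finite $L'/L$ and every $s\in B(L')$, the representation $T_{p,s}$ is semistable, and evaluation at $s$ identifies $D\otimes_{L_0}L'_0$ with $D_\st(T_{p,s})\subset T_{\dR,s}$, compatibly with $\varphi$.
\end{theorem}

When $f$ has good reduction along $s_0$, the isocrystal $D$ comes from the crystalline cohomology of the special fiber.

\section{Flat sections and the Hodge filtration}

For $s\in S(\C_p)$ and $\delta$ in the fiber of $T_\dR$ at $s$, there is a unique formal flat section of $T_\dR$ at $s$ with value $\delta$. We say that $\delta$ \emph{stays in $F^j$} if this is a section of $F^jT_\dR$. The condition is algebraic, so it means the same over $\C_p$ and, through $\iota$, over $\C$.

\subsection{Zeros of analytic functions}

\begin{lemma}[{cf.\ \cite[\S5]{MP12}}]\label{lem:zeros}
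Let $B$ be a closed polydisc of positive dimension over $\C_p$, and let $V\subset\mathscr O(B)^m$ be a finite-dimensional $\Q_p$-vector space. Then
\[
Z(V)=\{b\in B(\C_p)\mid g(b)=0\text{ for some non-zero }g\in V\}
\]
is closed and nowhere dense in $B(\C_p)$.
\end{lemma}

\begin{proof}
Fix a basis of $V$, and let $\Sigma\subset V$ be the set of vectors whose coordinates have maximal absolute value $1$. It is compact. Given a sequence $b_i\in Z(V)$, choose $g_i\in\Sigma$ with $g_i(b_i)=0$. After passing to a subsequence, $g_i$ converges uniformly on $B$ to some $g\in\Sigma$, and so
\begin{equation}\label{eq:limit}
g(b_i)\longrightarrow0,\qquad g\neq0.
\end{equation}
If $b_i\to b$, then $g(b)=0$. Thus $Z(V)$ is closed.

Suppose $Z(V)$ contains a smaller polydisc. Restriction of functions to it is injective, so we may assume that $Z(V)=B(\C_p)$ and that $B$ is the unit polydisc. Choose points $c_1,\dots,c_r\in B(\C_p)$ such that no non-zero element of the $\C_p$-span of $V$ vanishes at all of them. Choose $t_1,\dots,t_r\in\mathscr O_{\C_p}$ with distinct residues. Lagrange interpolation gives a polynomial map $\gamma$ from the unit disc to $B$ with $\gamma(t_j)=c_j$. Then $\gamma^*$ is injective on $V$, so we may assume that $B$ is the unit disc.

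Now take $b_i\in\mathscr O_{\C_p}$ with pairwise distinct residues, and let $g$ be as in \eqref{eq:limit}. A non-zero component of $g$, rescaled to have Gauss norm $1$, reduces to a non-zero polynomial over $\overline{\mathbb F}_p$. It therefore has absolute value $1$ at all but finitely many $b_i$. This contradicts \eqref{eq:limit}.
\end{proof}

\subsection{The two steps}

\begin{definition}
For a tensor construction $T$, let $Z(T)\subset S(\C_p)$ be the closure of the set of $s\in S(\Qpbar)$ with the following property: there is a $v\in T_{p,s}$, fixed by an open subgroup of inertia, such that $v_\dR$ does not stay in $F^0$.
\end{definition}

\begin{proposition}[Crystalline step]\label{prop:crystalline}
The set $Z(T)$ is nowhere dense.
\end{proposition}

\begin{proof}
If $\dim S=0$, then $Z(T)$ is empty. Otherwise, let $\Omega\subset S(\C_p)$ be a non-empty open set. As $S$ is smooth, $\Omega$ contains a point $s_0\in S(\Qpbar)$. Take $B$ and $D$ as in Theorem \ref{thm:shimizu}, and shrink $B$ so that $B(\C_p)\subset\Omega$ and $T_\dR/F^0$ is free on $B$. Put
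\[
\Lambda=(D\otimes_{L_0}\Qpbr)^{\varphi=1}.
\]
This is a $\Q_p$-vector space of dimension at most $\dim_{L_0}D$. Its elements are flat sections of $T_\dR$ over $B_{\C_p}$. Let $V$ be the image of $\Lambda$ in $\Gamma(B_{\C_p},T_\dR/F^0)$.

Let $s\in B(\Qpbar)$, and let $v\in T_{p,s}$ be fixed by an open subgroup of inertia. Choose $L'/L$ finite such that $s\in B(L')$ and the inertia group $I$ of $L'$ fixes $v$. Since $T_{p,s}$ is semistable,
\[
(T_{p,s}\otimes B_\st)^I=D_\st(T_{p,s})\otimes_{L'_0}\Qpbr=D\otimes_{L_0}\Qpbr.
\]
The element $v\otimes1$ lies in this space and is fixed by $\varphi$. So $v_\dR$ is the value at $s$ of some $\lambda\in\Lambda$. Let $g\in V$ be the image of $\lambda$. We have $g(s)=0$, because $v_\dR\in F^0$. If $v_\dR$ does not stay in $F^0$, then $g\neq0$, and hence $s\in Z(V)$.

Since $B(\C_p)$ is open in $S(\C_p)$ and $Z(V)$ is closed in it, we get $Z(T)\cap B(\C_p)\subset Z(V)$. By Lemma \ref{lem:zeros}, $Z(T)$ does not contain $\Omega$.
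\end{proof}

\begin{proposition}[Analytic step]\label{prop:analytic}
Let $T$ be a tensor construction of weight zero and $s\in S(\C)$. Suppose that $\delta\in T_{B,s}\otimes\C$ stays in $F^0$.
\begin{enumerate}
\item If $\delta$ is rational, then $M_s$ fixes $\delta$.
\item If $T=\bigwedge^dE$ and $\delta\in\bigwedge^d\mf m_{s,\C}$, then $\mf m_s^+$ annihilates $\delta$.
\end{enumerate}
\end{proposition}

\begin{proof}
The flat section through $\delta$ extends to the universal cover of $S(\C)$. Its image in $T_\dR/F^0$ is holomorphic and has vanishing Taylor series at one point, so it is zero. Hence the orbit $\pi_1(S(\C),s)\cdot\delta$ lies in $F^0T_{\dR,s}$.

(1) We argue as in \cite[Proposition 3.3.2]{LL25}. The orbit consists of rational classes in $F^0$, which are of type $(0,0)$. They lie in a lattice and have the same length for the polarization, which is definite on real classes of type $(0,0)$. So the orbit is finite, and the connected group $M_s$ fixes $\delta$.

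(2) Let $N\subset\bigwedge^d\mf m_{s,\C}$ be the span of the orbit. It is a representation of $\mf m_{s,\C}$ contained in $F^0$. The element $h_s$ induces the Hodge grading on $\bigwedge^d\mf m_{s,\C}$, so it acts on $N$ semisimply with non-negative eigenvalues. Its trace on $N$ is zero, as $\mf m_{s,\C}$ is semisimple. Hence $h_s$ acts as zero on $N$, and so does the ideal it generates.
\end{proof}

\section{Proofs of the results on algebraic cycles}

\subsection{Reduction to a single class}
Put $T_0=\End(E)$, a tensor construction of weight zero.

\begin{lemma}\label{lem:one-class}
If $s$ is exceptional, then $T_{0,B,s}$ contains a motivated class which is not fixed by $M_s$.
\end{lemma}

\begin{proof}
Let $\pi$ be the orthogonal projector of $E_{B,s}$ onto $\mf g_s$ for the trace form. It commutes with $G_s$, so it is motivated by (M1). Suppose that $M_s$ fixes $\pi$. Then $[\mf m_s,\mf g_s]\subset\mf g_s$. We show that every $\Q$-simple ideal $\mf a$ of $\mf m_s$ lies in $\mf g_s$, so that $s$ is not exceptional.

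The intersection $\mf a\cap\mf g_s$ is an ideal of $\mf a$, so it suffices to show that it is non-zero. Let $\mu\in E_{B,s}\otimes\C$ be the operator acting by $j$ on $H^{j,j'}(X_s)$. By (M1) it lies in $\mf g_{s,\C}$, so $[\mu,\mf a_\C]\subset\mf g_{s,\C}$. Also $[\mu,\mf a_\C]\subset\mf a_\C$, since $\mf a_\C$ is the sum of its Hodge components. If $\mf a\cap\mf g_s=0$, it follows that $\mf a$ is purely of type $(0,0)$. A subgroup of finite index in $\pi_1(S(\C),s)$ then preserves $\mf a$, a lattice in $\mf a$, and a definite form on $\mf a$. It acts on $\mf a$ through a finite group, so $M_s$ acts trivially on $\mf a$. This is impossible, as $\mf a$ is not abelian.
\end{proof}

\begin{lemma}\label{lem:spread}
Let $\mathcal E$ be the set of $s\in S(\C_p)$ such that $T_{0,B,s}$ contains a motivated class not fixed by $M_s$. Then $\mathcal E\cap S(\Qpbar)$ is dense in $\mathcal E$.
\end{lemma}

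\begin{proof}
Let $s\in\mathcal E$, and let $\delta$ be such a class. It is described by finitely many auxiliary varieties, polarizations and cycles. These data and the point $s$ descend to a finitely generated $\Qpbar$-subalgebra $A\subset\C_p$. After localizing $A$, we may assume that $W=\Spec A$ is smooth, that the auxiliary varieties are smooth projective $W$-schemes with relatively ample line bundles, and that the cycles are flat over $W$. The inclusion $A\subset\C_p$ is a point $w\in W(\C_p)$ lying over $s$.

Relative cycle classes are flat sections, and $\star$, cup product and pushforward are morphisms of local systems. So $\delta$ extends to a flat section of the pullback of $T_{0,B}$ to $W(\C)$ which is motivated at every point. Since $W(\C)$ is connected in the complex topology, the value of this section at any point is a parallel transport of $\delta$ along a path in $S(\C)$. It is therefore not fixed by the connected monodromy group. Thus $W(\C_p)$ maps into $\mathcal E$. Finally, $W$ is smooth, so $w$ is a limit of points of $W(\Qpbar)$.
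\end{proof}

\subsection{The proofs}

\begin{proof}[Proof of Theorem \ref{thm:main}]
Take $Z=Z(T_0)$. It is closed, and it is nowhere dense by Proposition \ref{prop:crystalline}. By Lemmas \ref{lem:one-class} and \ref{lem:spread}, it suffices to show that $Z$ contains $\mathcal E\cap S(\Qpbar)$.

Let $s$ be a point of this set, and $\delta$ a motivated class not fixed by $M_s$. By \S\ref{ss:comparison}, its $p$-adic realization $v$ is fixed by an open subgroup of inertia, and $v_\dR$ is its de Rham realization. By Proposition \ref{prop:analytic}(1), $v_\dR$ does not stay in $F^0$. Hence $s\in Z$.
\end{proof}

\begin{proof}[Proof of Corollary \ref{cor:cycles}]
By (M1), the line spanned by $\delta$ is stable under $G_s$, which contains $M_s$. As $M_s$ is connected and semisimple, it fixes $\delta$. So $\delta$ has finite monodromy orbit and extends to a flat section over a connected finite \'etale cover. This section is motivated everywhere by (M3).

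The variational Hodge conjecture asserts that such a section is algebraic at every point. Parallel transport then maps the algebraic classes on $X_s^n$ injectively to algebraic classes on a very general fiber. Specialization gives the opposite inequality of ranks.
\end{proof}

\begin{proof}[Proof of Corollary \ref{cor:hodge}]
Let $s$ be a smooth point of $W$. If $s$ were not exceptional, then $M_s$ would normalize $M_W$ by Lemma \ref{lem:normal}, and $\Lie M_W$ would be a non-zero proper ideal of $\mf m_s$. So the smooth locus of $W$ lies in $Z$. It is dense in $W(\C_p)$, and $Z$ is closed.

For the last assertion, let $P$ be the generic Mumford--Tate group. By \cite[\S5]{And92}, $M_S$ is normal in $P^{\mathrm{der}}$. If $M_S=1$, the period map is constant and there is nothing to prove. Otherwise $M_S=P^{\mathrm{der}}$. Let $W$ be a component of the Hodge locus of positive period dimension, with generic Mumford--Tate group $P_W\subsetneq P$. Then $M_W\neq1$ by the theorem of the fixed part. The Hodge cocharacters of all fibers have the same image in $P/P^{\mathrm{der}}$, so $P_W$ surjects onto this torus. Hence $P_W$ does not contain $P^{\mathrm{der}}$. As $M_W\subset P_W$, we get $M_W\neq M_S$.
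\end{proof}

\section{Proofs of the results on Galois representations}\label{s:galois}

We use the notation of \S\ref{ss:intro-galois}. Let $e$ be the relative dimension of $f$. Define
\[
Z'=\coprod_\tau\ \bigcup_{d=0}^{\dim\mf m_p}\ \bigcup_{a=0}^{de}Z\Bigl(\bigl(\textstyle\bigwedge^dE\bigr)(a)\Bigr),
\]
where the sets indexed by $\tau$ are formed for the family over $S_\tau$. This is a finite union, so $Z'$ is closed and nowhere dense by Proposition \ref{prop:crystalline}.

Fix a closed point $s$ with residue field $k'$, and write $\mf m=\mf m_{p,s}$ and $\mf h=\mf h_s$. The subspace $\mf h\subset\mf m\subset E_{p,s}$ is stable under $\Gal(\overline{k'}/k')$. For $\sigma:k'\to\C_p$, let $t_\sigma$ be the integer such that the de Rham character $\det\mf h$ is isomorphic to $\Q_p(-t_\sigma)$ on an open subgroup of inertia at $\sigma$.

\subsection{The local argument}

\begin{proposition}\label{prop:local}
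Suppose that $\sigma(s)\notin Z'$ and $t_\sigma\geq0$. Extend $\sigma$ to $\overline{k'}$. Then $\mf h$ contains every simple ideal of $\mf m$ that has a non-zero Hodge--Tate weight at $\sigma$.
\end{proposition}

\begin{proof}
Replace the decomposition group at $\sigma$ by an open subgroup which preserves each simple ideal of $\mf m$. For a stable subspace $\mf a\subset E_{p,s}$, write $\mf a_\dR$ for the corresponding subspace of $E_{\dR,\sigma(s)}\otimes\C_p$. By Lemma \ref{lem:normal} and \S\ref{ss:comparison}, $\mf m_\dR$ is the complexified monodromy Lie algebra at $\sigma(s)$. Let $\mf m^+\subset\mf m_\dR$ be the ideal of \S\ref{ss:tensor}. The comparison isomorphism respects Lie brackets.

Let $d=\dim\mf h$, and let $\delta$ span $\bigwedge^d\mf h_\dR$. The line $(\bigwedge^d\mf h)(t_\sigma)$ is fixed by an open subgroup of inertia, and $0\leq t_\sigma\leq de$. As $\sigma(s)\notin Z'$, the class $\delta$ stays in $F^{t_\sigma}$, and hence in $F^0$. By Proposition \ref{prop:analytic}(2), $\mf m^+$ annihilates $\delta$. Therefore $\mf m^+$ normalizes $\mf h_\dR$.

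Let $\mf n$ be the largest ideal of $\mf m$ which normalizes $\mf h$. It consists of those $x$ such that $x$ and all its iterated brackets with elements of $\mf m$ normalize $\mf h$. These are linear conditions, so the formation of $\mf n$ commutes with extension of scalars. Thus $\mf n_\dR\supset\mf m^+$.

Let $\mf a$ be a simple ideal of $\mf m$ with a non-zero Hodge--Tate weight at $\sigma$. Then $\mf a_\dR$ is not purely of type $(0,0)$, so it meets $\mf m^+$ non-trivially. Hence $\mf a\cap\mf n\neq0$, and so $\mf a\subset\mf n$. It follows that $\mf a\cap\mf h$ is an ideal of $\mf a$ containing $[\mf h,\mf a]$. If it were zero, an open subgroup of the Galois group would act trivially on $\mf a$, contrary to the assumption on Hodge--Tate weights. So $\mf a\subset\mf h$.
\end{proof}

\subsection{The global argument}
For $\sigma:k'\to\C_p$, let $\bar\sigma$ be the embedding such that $\iota\bar\sigma$ is the complex conjugate of $\iota\sigma$.

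\begin{lemma}\label{lem:purity}
We have $t_\sigma+t_{\bar\sigma}=0$ for all $\sigma$. If $\mf h$ is reductive, or if $k'$ contains no CM field, then $t_\sigma=0$ for all $\sigma$.
\end{lemma}

\begin{proof}
The character $\det\mf h$ is de Rham above $p$, so it comes from an algebraic Hecke character \cite[Chapter III]{Ser68}. Up to an overall sign, the infinity type of this Hecke character is $(t_\sigma)_\sigma$. Its weight is zero, because $E_{p,s}$ is pure of weight zero \cite{Del74}. This gives the first assertion.

If $k'$ contains no CM field, every algebraic Hecke character of $k'$ has constant infinity type, so all $t_\sigma$ vanish. If $\mf h$ is reductive, then $\operatorname{tr}(\operatorname{ad}x|_{\mf h})=0$ for all $x\in\mf h$. The character $\det\mf h$ then has finite order, and again all $t_\sigma$ vanish.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:galois}]
(1) If $f$ has no compact factors, then by \S\ref{ss:tensor} every simple ideal of $\mf m$ has a non-zero Hodge--Tate weight at every $\sigma$. Since $\mf h\neq\mf m$, Proposition \ref{prop:local} shows that $\sigma(s)\in Z'$ whenever $t_\sigma\geq0$. By Lemma \ref{lem:purity}, this inequality holds for at least half of the embeddings $\sigma$, and for all of them under either additional hypothesis.

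(2) Suppose that no conjugate of $s$ lies in $Z'$. We claim that no $t_\sigma$ is positive. If $t_\sigma\geq0$, the proof of Proposition \ref{prop:local} shows that $\mf m^+$ annihilates the non-zero class $\delta$. So $\delta$ has type $(0,0)$. As $\delta\in F^{t_\sigma}$, this forces $t_\sigma=0$. By Lemma \ref{lem:purity}, all $t_\sigma$ therefore vanish, and Proposition \ref{prop:local} applies at every $\sigma$.
\end{proof}

\begin{proof}[Proof of Corollary \ref{cor:hypersurfaces}]
The monodromy group on the middle cohomology is the full symplectic group \cite[Th\'eor\`eme 5.10]{Del74}, whose real points are not compact. Let $U$ be the complement of $Z'$. For $Y$ as in the statement, Theorem \ref{thm:galois}(1) shows that the Lie algebra of the Galois image on $H^n(Y_{\overline\Q},\Q_p)$ surjects onto $\mf{sp}$ modulo scalars. Its derived algebra is therefore $\mf{sp}$. The similitude character is a non-zero power of the cyclotomic character, so the image is open.

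The other cohomology groups of $Y$ are spanned by powers of the hyperplane class. By the first fundamental theorem of invariant theory, the symplectic invariants in the cohomology of a power of $Y$ are generated by hyperplane classes and diagonals. So all Tate classes on powers of $Y$ are $\Q_p$-linear combinations of algebraic classes.
\end{proof}

\end{document}
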